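\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\SVect}{\text{\upshape SVect}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
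\numberwithin{equation}{section}

\begin{document}

\title{Wandering solutions of the Euler equation\\ on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Euler equation of an ideal fluid has wandering open sets of initial data on every closed oriented Riemannian surface, with the possible exception of non-flat tori. This holds both for smooth velocity fields and in the Yudovich space of fields with bounded vorticity, and no symmetry is imposed. The result extends Nadirashvili's theorem to fluids without boundary, a problem raised by Drivas and Elgindi and by Khesin. On spheres and flat tori our wandering vorticities are dense in $L^1$, and the $L^1$-norm of their gradient grows at least linearly in time. On flat tori and hyperbolic surfaces we show moreover that the wandering points form an open and dense subset of the Yudovich space. The proofs compare the twisting of fluid particles which is forced by energy conservation with the twisting which is allowed by the level sets of a returning vorticity.
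\end{abstract}

\section{Introduction}

A Hamiltonian system with compact energy levels is recurrent: every open set of initial conditions meets itself again at arbitrarily large times. An ideal fluid on a closed manifold is a time-reversible Hamiltonian system whose particles have nowhere to escape, and yet its evolution is expected to be irreversible. In this paper we prove that Poincar\'e recurrence does fail for ideal fluids on closed surfaces.

Let $M$ be a closed oriented Riemannian surface. The velocity $u_t$ of the fluid solves the Euler equation
\begin{equation}\label{euler}
\partial_tu+\nabla_uu=-\nabla p\,,\qquad \diver u=0\,.
\end{equation}
Its \emph{vorticity} $\omega_t=\rot u_t$ is a function carried by the particles: if $X_t:M\to M$ is the flow of $u_t$, then
\begin{equation}\label{transport}
\omega_t\circ X_t=\omega_0\,.
\end{equation}
Eq.~\eqref{euler} defines a global flow $\cS_t$ on smooth fields, and also on the \emph{Yudovich space} $\cY$ of fields with bounded vorticity. A nonempty open set $\cU$ in such a phase space is called \emph{wandering} if $\cS_t(\cU)\cap\cU=\emptyset$ for all sufficiently large $|t|$. Its elements are called wandering points.

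Nadirashvili~\cite{Na} found a wandering set for the fluid in an annulus, where the two boundary circles can be made to rotate at different speeds. Drivas, Elgindi and Jeong~\cite{DEJ} obtained wandering sets near stable steady flows in a periodic channel. Enciso, Fern\'andez and Nualart~\cite{EFN} recently constructed, again in annular domains, open sets of discontinuous vorticities which do not return at any nonzero time. On the torus, Shnirelman~\cite{Sh} proved a wandering theorem in an extended phase space, which records the map $X_t$ as well as the vorticity, and in a Besov class where smooth functions are not dense.

Motivated by~\cite{Na,Sh}, Khesin, Kuksin and Peralta-Salas~\cite{KKP} showed that the Euler flow on a closed $3$-manifold is not mixing; see also~\cite{CT}. Their obstruction comes from invariants of the vorticity. As stressed in~\cite{Kh}, such invariants say nothing about the dynamics inside a coadjoint orbit, whereas a wandering set does. The existence of wandering sets on surfaces without boundary is listed as open in~\cite{Kh}, and for the space $\cY$ it is Problem~2 in the survey of Drivas and Elgindi~\cite{DE}. The closest results that we know concern small scale creation on the flat torus. Jeong, Yao and Zhou~\cite{JYZ} proved superlinear growth of the vorticity gradient for an open set of smooth data, and Alazard and Said~\cite{AS} proved that generic solutions are unbounded in Sobolev norms. Growth of a derivative does not by itself prevent a return in the uniform norm.

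Our approach is the following. If a solution comes back close to its initial state at time $t$, then $X_t$ almost preserves the level sets of the vorticity. We choose these level sets so that they restrict the twisting of $X_t$. Then we use a quantity measuring this twisting whose rate of change has a sign at all times, however filamented the vorticity may become. On spheres and flat tori this quantity is the mutual winding of the particles of a concentrated vortex. In higher genus it is the area swept by material curves.

This leads to the two main results of the article. First, \emph{on every closed oriented Riemannian surface which is not a non-flat torus, the Euler flow has wandering sets, both among smooth fields and in $\cY$}, see Theorem~\ref{thm:main}. The metric is arbitrary for the sphere and for genus at least two. Second, \emph{on flat tori and on hyperbolic surfaces the wandering points are open and dense in $\cY$}, see Theorem~\ref{thm:dense}.

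The smooth wandering sets can be located quite freely. On spheres and flat tori they are dense for the $L^1$-norm of the vorticity, and all their solutions obey $\|\nabla\omega_t\|_{L^1}\ge c|t|-C$ (Theorem~\ref{thm:low}). In higher genus they accumulate, in the $C^\infty$-topology, at every nonzero potential flow (Theorem~\ref{thm:high}). We do not settle the case of non-flat tori, nor that of closed $3$-manifolds, see Remark~\ref{rem:last}.

Several ingredients come from earlier work. Averaged winding numbers of area-preserving maps were studied by Gambaudo and Ghys~\cite{GG}, and averaged twisting was applied to fluids in~\cite{DEJ}. The use of energy to keep a vortex concentrated is due to Turkington~\cite{Tu}. Swept areas were estimated through a primitive of the area form on the universal cover by Polterovich~\cite{Po}. Finitely valued vorticities are used to obtain exactly invariant sets in~\cite{EFN}. Finally, the identity in the proof of Proposition~\ref{p:closed} is a variant of the rotation virial of~\cite{AS}, adapted to bounded vorticity and to curvature.

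In Section~\ref{s:prel} we fix the notation. Sections~\ref{s:wind} and~\ref{s:vortex} deal with spheres and flat tori, and Section~\ref{s:genus} with higher genus. Section~\ref{s:rigid} prepares the density theorem. The main results are stated and proved in Section~\ref{s:main}.

\section{Divergence-free vectorfields on Riemannian surfaces}\label{s:prel}

Throughout, $M$ is a smooth closed connected oriented surface with a Riemannian metric $(\cdot,\cdot)$, distance $d$ and area form $\mu$. We write $|S|$ for the area of a set, $|\gamma|$ for the length of a path, $\|\cdot\|_p$ for the $L^p$-norm and $\langle\cdot,\cdot\rangle$ for the $L^2$-product. Paths are piecewise $C^1$, and functions are integrated against $\mu$.

The vorticity of a field $u$ with dual $1$-form $u^\flat$ is defined by $du^\flat=(\rot u)\mu$, and its energy is $\cE(u)=\|u\|_2^2$. We denote by $\SVect^k$ the space of divergence-free fields of class $C^k$, where always $k>3$ is a non-integer or $k=\infty$. Solutions in these spaces are called \emph{classical}. The space $\cY$ consists of the divergence-free fields with finite norm
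$$\|u\|_\cY=\|u\|_2+\|\rot u\|_\infty\,.$$

Let $G(x,y)$ be the symmetric Green function with zero mean, $-\Delta_xG=\delta_y-1/|M|$. Every point is the center of a conformal chart $\{|z|<1\}$ in which the metric is equivalent to the Euclidean one and
\begin{equation}\label{green}
G(z,z')+\tfrac1{2\pi}\log|z-z'|\quad\text{is bounded in }C^1,
\end{equation}
with constants independent of the point. The Biot--Savart kernel is given by $K(\cdot,y)^\flat=-*d\,G(\cdot,y)$, and we use the letters $G,K$ also for the corresponding integral operators. We have $|Kf|=|\nabla Gf|$ and
\begin{equation}\label{kernel}
|K(x,y)|\le \frac C{d(x,y)}\,,\qquad \|Kf\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}\,,\qquad \|Kf\|_1\le C\|f\|_1\,.
\end{equation}
If $\Pi$ is the orthogonal projection onto the harmonic fields and $\omega=\rot u$, then
\begin{equation}\label{hodge}
u=\Pi u+K\omega\,,\qquad \cE(u)=\|\Pi u\|_2^2+\langle G\omega,\omega\rangle\,.
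\end{equation}

We shall use the following standard facts of the Yudovich theory, see~\cite{Yu,MP} and~\cite[Chapter~17]{Ta}. They rest on the elliptic estimate $\|\nabla u\|_p\le Cp\|u\|_\cY$, $2\le p<\infty$, which holds on any closed surface.
\begin{enumerate}
\item Each $u_0\in\cY$ defines a unique global solution $u_t=\cS_t(u_0)$. It conserves the energy, is bounded in $\cY$, and is continuous in $(t,x)$. The spaces $\SVect^k$ are invariant.
\item The maps $X_t$ are area-preserving homeomorphisms, $X_t^{\pm1}$ are H\"older continuous, and \eqref{transport} holds.
\item If $u_0^n\to u_0$ in $L^2$ and $u_0^n$ is bounded in $\cY$, then $u^n\to u$ and $X^n\to X$ uniformly on $M\times[-T,T]$ for every $T$. The fields $u_0^n$ can be chosen smooth.
\end{enumerate}
For a given solution we write $V=\sup_t\|u_t\|_\infty\le C\|u_0\|_\cY$, and for a function $f$ we write $f^t=f\circ X_t^{-1}$. On a sphere $\Pi=0$, and on a flat torus $\Pi u_t$ is the mean velocity, which is conserved. In these two cases $\langle G\omega_t,\omega_t\rangle$ is therefore conserved as well.

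\section{Winding numbers of fluid particles}\label{s:wind}

In this section and the next, $M$ is a sphere with an arbitrary metric or a flat torus, and $u_t$ is a solution in $\cY$. On pairs of distinct points of $M$ consider the $1$-form
$$\eta_{(x,y)}(v,w)=(K(x,y),v)+(K(y,x),w)\,.$$
Near the diagonal its leading part is $\frac1{2\pi}d\arg(z-z')$.

\begin{definition}
The \emph{winding number} $W_t(a,b)$ of two distinct particles is the integral of $\eta$ along the path $s\mapsto(X_sa,X_sb)$ from $s=0$ to $s=t$. For bounded functions $f,g$ we set $W_t[f,g]=\iint f(a)g(b)W_t(a,b)$.
\end{definition}

Since the flow preserves area,
\begin{equation}\label{rate}
W_t[f,g]=\int_0^t\big\langle f^s\,Kg^s+g^s\,Kf^s,\,u_s\big\rangle\,ds\,.
\end{equation}
The form $\eta$ is not closed, so $W_t$ is not a homotopy invariant. On a flat torus, $\eta$ is the pullback of $\eta_0=K(\cdot,0)^\flat$ under $(x,y)\mapsto x-y$, and the defect is controlled by a linear isoperimetric inequality.

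\begin{lemma}\label{l:iso}
Let $M$ be a flat torus. If a loop $\ell$ is contractible in $M\setminus\{0\}$, then $|\int_\ell\eta_0|\le C|\ell|$.
\end{lemma}

\begin{proof}
Cut $M$ along two closed geodesics through $0$ into an open parallelogram $Q$. Write $d\eta_0=-\mu/|M|=\sigma+d\nu$, where $\sigma$ is compactly supported in $Q$ and $\nu$ is smooth on $M$. The universal cover of $M\setminus\{0\}$ is tiled by copies $Q'$ of $Q$, each carrying a copy $\sigma_{Q'}$ of $\sigma$. Their adjacency graph is the $4$-regular tree. Orient its edges away from a fixed end, so that each vertex has one incoming and three outgoing edges.

For an edge $Q'\to Q''$ choose a primitive of $\sigma_{Q'}-\sigma_{Q''}$ with compact support in the union of $Q'$, $Q''$ and their common open side. Up to signs and deck transformations, two such forms suffice. So half the sum of these forms over all edges is bounded, and its differential is $\frac12(3-1)\sum\sigma_{Q'}$. Adding $\nu$, we get a bounded primitive of $d\eta_0$ on the cover. It differs from $\eta_0$ by an exact form, and $\ell$ lifts to a closed loop.
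\end{proof}

The next proposition says that two particles in one material disc wind in the same way relative to outside particles, unless the disc has been stretched.

\begin{proposition}\label{p:rect}
Let $D\subset M$ be a closed topological disc, $a,a'\in D$ and $b,b'\notin D$. Let $\gamma_0\subset D$ be a path from $a'$ to $a$, and $\gamma_t\subset X_t(D)$ a path from $X_ta'$ to $X_ta$. Then
$$
|W_t(a,b)-W_t(a',b)-W_t(a,b')+W_t(a',b')|\le C\big(V|t|+I(b)+I(b')\big)\,,
$$
where $C$ depends only on $M$, and
$$
I(b)=\int_{\gamma_0}\frac{dl}{d(\cdot,b)}+\int_{\gamma_t}\frac{dl}{d(\cdot,X_tb)}\,.
$$
\end{proposition}

\begin{proof}
Consider the loop in space-time which follows $\gamma_0$ at time $0$, then the trajectory of $a$, then $\gamma_t$ backwards at time $t$, and finally the trajectory of $a'$ backwards. It lies in the tube $\{(x,s):x\in X_s(D)\}$, which is contractible.

On a torus, $(x,s)\mapsto x-X_sb$ maps the tube into $M\setminus\{0\}$. The image of the loop has length at most $4V|t|+|\gamma_0|+|\gamma_t|$, and $|\gamma_0|+|\gamma_t|\le CI(b)$. Lemma~\ref{l:iso} and \eqref{kernel} give $|W_t(a,b)-W_t(a',b)|\le C(V|t|+I(b))$. The same holds for $b'$.

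On a sphere, in a global conformal coordinate, we have
$$G(z,z')=-\tfrac1{2\pi}\log|z-z'|+g(z)+g(z')$$
for some function $g$. Consider the quadruples with $\{x_1,x_2\}\cap\{x_3,x_4\}=\emptyset$, and let $\eta_{ij}$ be the form $\eta$ in the variables $(x_i,x_j)$. The terms containing $g$ cancel in
$$
\eta_{13}-\eta_{23}-\eta_{14}+\eta_{24}=\frac1{2\pi}\,d\arg\frac{(z_1-z_3)(z_2-z_4)}{(z_2-z_3)(z_1-z_4)}\,,
$$
so this form is closed. Its integral over the image of our loop under $(x,s)\mapsto(x,X_sa',X_sb,X_sb')$ is therefore zero. The trajectory of $a$ contributes the alternating sum to be estimated, and that of $a'$ contributes nothing. The paths $\gamma_0,\gamma_t$ contribute at most $C(I(b)+I(b'))$.
\end{proof}

\section{Concentrated vortices split into islands}\label{s:vortex}

By~\eqref{rate}, a positive vortex $\rho$ winds around itself at a rate governed by $\int\rho|K\rho|^2$. We first show that large energy makes this rate large, whatever the shape of the vortex.

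\begin{lemma}\label{l:virial}
For each $A\ge1$ there are $c,\delta_0>0$ with the following property. If $\delta<\delta_0$ and $\rho$ is a probability density such that
$$
\rho\le A\delta^{-2}\,,\qquad \iint\rho(x)\rho(y)\log\frac{d(x,y)}\delta\le A\,,
$$
then $\int\rho|K\rho|^2\ge c\,\delta^{-2}$.
\end{lemma}

\begin{proof}
By the first assumption, the negative part of the logarithm contributes at most $CA$ to the double integral. Hence $\int\rho(y)\log_+(d(x_0,y)/\delta)\le CA$ for some point $x_0$. Take the conformal chart centered at $x_0$. Given $\theta>0$, Chebyshev's inequality provides $R=R(A,\theta)$ such that the mass of $\rho$ outside $B=\{|z|<R\delta\}$ is at most $\theta$. We assume that $R\delta$ is small.

Let $Z$ be the radial field $z$, cut off between the radii $R\delta$ and $2R\delta$. Then $|Z|\le CR\delta$ and $|\nabla Z|\le C$. By~\eqref{green} the function
$$H(x,y)=d_xG(Z(x))+d_yG(Z(y))$$
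is bounded by a constant depending only on $M$, and it equals $-\frac1{2\pi}+O(R\delta)$ on $B\times B$. Choosing first $\theta$ and then $\delta_0$ small, we obtain
$$
2\int\rho\,(Z,\nabla G\rho)=\iint H(x,y)\rho(x)\rho(y)\le-\frac{(1-\theta)^2}{2\pi}+C\theta+CR\delta\le-\frac1{4\pi}\,.
$$
Thus $\int\rho|K\rho|\ge c/(R\delta)$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

We now share a concentrated vortex among many disjoint islands of high vorticity, each of which extends far beyond the vortex. The tips of the islands must then wind around each other much faster than their bodies.

\begin{proposition}\label{p:vortex}
Let $\bar u\in\SVect^\infty$ and $0<\Gamma<1$. There are $u_*\in\SVect^\infty$ and $c_*,C_*>0$ such that $\|\rot u_*-\rot\bar u\|_1\le4\Gamma$ and the following holds. If $\|u_0-u_*\|_\cY<1$, $t\in\R$, and $w$ is a smooth function with $\|w-\omega_t\|_\infty\le1$, then
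\begin{equation}\label{growth}
\|\nabla w\|_1\ge c_*|t|-C_*\,.
\end{equation}
\end{proposition}

\begin{proof}
The proof has three steps.
\medskip

\noindent{\bf Step 1}: Construction of $u_*$. Put $\bar\omega=\rot\bar u$ and $m=2\|\bar\omega\|_\infty+6$. In a conformal chart with polar coordinates $(r,\vartheta)$, fix $r_0<1/2$ so small that $m\,|\{r\le2r_0\}|\le\Gamma$. For an integer $N\ge2$ and $0<\delta<r_0/4$, to be chosen later, define for $1\le j\le N$
\begin{align*}
D_j&=\{\delta\le r\le r_0,\ |\vartheta-2\pi j/N|\le 1/N\}\,,\\
D_j^+&=\{\delta/2\le r\le 2r_0,\ |\vartheta-2\pi j/N|\le 2/N\}\,.
\end{align*}
The sets $D_j^+$ are disjoint closed topological discs. Let $0\le\chi_j\le1$ be smooth, equal to $1$ on $D_j$ and supported in $D_j^+$. Let $\rho_j\ge0$ be smooth and supported in $D_j\cap\{r\le2\delta\}$, with $\int\rho_j=1/N$ and $\rho_j\le C\delta^{-2}$. Here $C$ does not depend on $N$, since the area of this set is comparable to $\delta^2/N$. Set $\rho=\sum\rho_j$ and
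$$
u_*=\bar u+K\Big(\Gamma\rho+m\sum_j\chi_j\Big)\,.
$$
Then $\omega_*=\rot u_*$ equals $\bar\omega+\Gamma\rho+m\sum\chi_j$ minus its mean, so $\|\omega_*-\bar\omega\|_1\le4\Gamma$. By the choice of $m$ there is a number $s_*$ with
\begin{equation}\label{levels}
\omega_*\ge s_*+3\ \text{ on }\bigcup D_j\,,\qquad \omega_*\le s_*-3\ \text{ outside }\bigcup D_j^+\,.
\end{equation}

\noindent{\bf Step 2}: A lower bound for the winding. Let $\|u_0-u_*\|_\cY<1$. In this step the constants may depend on $\bar u$ and $\Gamma$, but not on $N$, $\delta$, $u_0$ or $t$. We have $\omega_t=\Gamma\rho^t+g^t$ with $\|g\|_\infty\le C$, and $\|\Pi u_t\|_\infty\le C$. Hence, by~\eqref{kernel} and~\eqref{hodge},
\begin{equation}\label{speeds}
\|u_t-\Gamma K\rho^t\|_\infty\le C\,,\qquad \|K\rho^t\|_\infty+V\le \frac C\delta\,,\qquad \|K\rho_j^t\|_\infty\le\frac C{\delta\sqrt N}\,.
\end{equation}
The conserved quantity $\langle G\omega_t,\omega_t\rangle$ equals $\Gamma^2\langle G\rho^t,\rho^t\rangle+O(1)$. Also $G=-\frac1{2\pi}\log d+O(1)$, and the support of $\rho$ has diameter at most $C\delta$. Therefore $\rho^t$ satisfies the assumptions of Lemma~\ref{l:virial} for all $t$, with $A$ independent of $N$ and $\delta$.

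Put $L(t)=\sum_{i\ne j}W_t[\rho_i,\rho_j]$. By~\eqref{rate}, \eqref{speeds} and Lemma~\ref{l:virial},
\begin{align*}
L'(t)&=2\int\rho^t\,(K\rho^t,u_t)-2\sum_j\int\rho_j^t\,(K\rho_j^t,u_t)\\
&\ge 2c\,\Gamma\delta^{-2}-C\delta^{-1}-CN^{-1/2}\delta^{-2}\,.
\end{align*}
We fix $N$ so that $CN^{-1/2}\le c\Gamma/2$. Then for all small $\delta$,
\begin{equation}\label{lower}
|L(t)|\ge c\,\Gamma\delta^{-2}|t|\,.
\end{equation}

\noindent{\bf Step 3}: An upper bound for the winding. From now on $C$ may also depend on $N$, and $C_\delta$ may depend on $\delta$ as well. Let $w$ be as in the statement. By~\eqref{transport} we have $|w\circ X_t-\omega_*|\le2$ almost everywhere, hence everywhere. By the coarea formula and Sard's theorem, $w$ has a regular value $s\in(s_*-1,s_*+1)$ whose level set has length at most $\|\nabla w\|_1$. By~\eqref{levels}, for each $i$ there is a component $\Omega_i$ of $\{w\ge s\}$ with
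$$X_t(D_i)\subset\Omega_i\subset X_t(D_i^+)\,.$$

Each boundary circle of $\Omega_i$ lies in a disc, so it separates $M$. Hence each component of $M\setminus\Omega_i$ has connected boundary. Given $a,a'\in D_i$, join $X_ta'$ to $X_ta$ by a minimizing geodesic, and bypass each of these components along its boundary, from the first to the last point of contact. This gives a path $\gamma_t\subset\Omega_i$ with $|\gamma_t|\le C+\|\nabla w\|_1$. Also join $a'$ to $a$ by a path $\gamma_0\subset D_i$ with $|\gamma_0|\le C$.

Let $\sigma_j$ be the multiple of the indicator function of $D_j$ with integral $1/N$. It is bounded uniformly in $\delta$. For $j\neq i$ apply Proposition~\ref{p:rect} with $D=D_i^+$ and $b,b'\in D_j$. Since $X_t$ preserves area, $\int_MI\le C(|\gamma_0|+|\gamma_t|)$. Integrating first against $\rho_j(b)\sigma_j(b')$ and then against $\rho_i(a)\sigma_i(a')$, we find
$$
\big|W_t[\rho_i-\sigma_i,\rho_j-\sigma_j]\big|\le CV|t|+C_\delta(1+\|\nabla w\|_1)\,.
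$$
By~\eqref{rate} and~\eqref{kernel}, $|W_t[\sigma_i,f]|\le CV|t|\,\|\sigma_i\|_\infty\|f\|_1$ for any $f$. As $W_t$ is symmetric, the three terms which contain $\sigma_i$ or $\sigma_j$ are bounded by $CV|t|$. Recalling that $V\le C/\delta$, we get
$$
|L(t)|\le C\delta^{-1}|t|+C_\delta(1+\|\nabla w\|_1)\,.
$$
Together with~\eqref{lower} this proves~\eqref{growth}, once $\delta$ is fixed small enough.
\end{proof}

\section{Swept area on surfaces of higher genus}\label{s:genus}

Let now $M$ have genus at least two. The harmonic part of the velocity is no longer conserved (cf.~\cite{GGK}), and it could absorb the energy of a vortex. We shall instead work in the regime where it carries almost all the energy.

Identify the universal cover $\widetilde M$ conformally with the half-plane $\{x+iy:y>0\}$. The lifted metric is equivalent to the hyperbolic one. We use the same letters for objects on $M$ and for their lifts, and we lift $X_t$ continuously from the identity. The hyperbolic area form is $d(dx/y)$, and $\mu$ differs from a multiple of it by an exact form on $M$. So $\mu$ has a \emph{bounded} primitive $\lambda$ on $\widetilde M$, which we fix.

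For a classical solution define
$$
\beta_t=\int_0^tX_s^*(i_{u_s}\mu)\,ds\,,\qquad \Lambda_t(a)=\int_0^t\lambda(u_s)(X_sa)\,ds\quad(a\in\widetilde M)\,.
$$
The form $\beta_t$ is closed, and its integral along a path is the signed area swept by this path. We write $\beta_t=\beta_t^H+dP_t$, where $\beta^H_t$ is harmonic and $P_t$ is a function on $M$. Note that $|\Lambda_t|\le CV|t|$.

\begin{lemma}\label{l:ident}
For each harmonic field $h$, and each path $\gamma$ in $\widetilde M$ from $a'$ to $a$,
\begin{gather}
\int_Mh^\flat\wedge\beta_t=\int_0^t\langle h,u_s\rangle\,ds\,,\label{flux}\\
\int_\gamma\beta_t=\int_{X_t\gamma}\lambda-\int_\gamma\lambda-\Lambda_t(a)+\Lambda_t(a')\,.\label{swept}
\end{gather}
In particular $\|\beta_t^H\|_\infty\le CV|t|$. Moreover,
\begin{equation}\label{action}
t\,\cE(u_0)=\int_0^t\langle\Pi u_0,u_s\rangle\,ds+\int_M\omega_0P_t\,.
\end{equation}
\end{lemma}

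\begin{proof}
The form $X_s^*(i_{u_s}\mu)$ is closed and $X_s^*h^\flat-h^\flat$ is exact. Hence
$$\int h^\flat\wedge X_s^*(i_{u_s}\mu)=\int h^\flat\wedge i_{u_s}\mu=\langle h,u_s\rangle\,,$$
which gives~\eqref{flux}. By Kelvin's theorem $X_s^*u_s^\flat-u_0^\flat$ is exact, so in the same way $\int u_0^\flat\wedge\beta_t=t\,\cE(u_0)$. Insert here $u_0=\Pi u_0+K\omega_0$. The coexact form $(K\omega_0)^\flat$ pairs to zero with $\beta_t^H$, and to $\int\omega_0P_t$ with $dP_t$. This proves~\eqref{action}. Finally, Cartan's formula gives $X_t^*\lambda-\lambda=\beta_t+d\Lambda_t$, which is~\eqref{swept}.
\end{proof}

The curve $X_t\gamma$ may be extremely long. The next lemma bounds the integral of $\lambda$ along it without using its length.

\begin{lemma}\label{l:index}
Let $\gamma,\gamma'$ be paths in $\widetilde M$ such that $X_t\gamma$ and $\gamma'$ have the same endpoints. Assume that the index of the loop $X_t\gamma-\gamma'$ vanishes outside a set $S$ with $|S|\le|M|$. Then
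$$
\Big|\int_{X_t\gamma}\lambda-\int_{\gamma'}\lambda\Big|\le C|S|^{1/2}\big(|\gamma|+|\gamma'|+V|t|\big)\,.
$$
\end{lemma}

\begin{proof}
Put $\kappa=1+1/d$, where $d$ is the distance on $\widetilde M$. Since $\im z\le C|z-z'|\,\kappa(z,z')$, the form $d\arg(z-z')$ has norm at most $C\kappa(z,z')$. Let $a',a$ be the endpoints of $\gamma$, and let $b\notin\gamma$. The function $X_s\gamma(\tau)-X_sb$ does not vanish on the rectangle of the parameters $(\tau,s)$, so its argument has zero increment along the boundary. Therefore the index $n$ of the loop satisfies
$$
|n(X_tb)|\le C\int_\gamma\kappa(\cdot,b)\,dl+C\int_{\gamma'}\kappa(\cdot,X_tb)\,dl+CV\sum_{x\in\{a,a'\}}\Big|\int_0^t\kappa(X_sx,X_sb)\,ds\Big|\,.
$$
Integrate this over $b\in X_t^{-1}(S)$. The maps $X_s$ preserve area, and $\int_E\kappa(x,\cdot)\le C|E|^{1/2}$ for every $x$ and every set with $|E|\le|M|$. By Stokes' theorem, the quantity to be estimated is $|\int_Sn|$.
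\end{proof}

\begin{proposition}\label{p:morse}
Every Morse function $f_*$ on $M$ has a $C^2$-neighborhood $\cN$ and a constant $C$ with the following property. If the flow of a classical solution satisfies $f_1\circ X_t=f_0$ for some $f_0,f_1\in\cN$, then
$$
\osc P_t\le C(1+V|t|)\,,\qquad \Big|\int_c\beta_t\Big|\le C
$$
for each component $c$ of a regular level set of $f_0$.
\end{proposition}

\begin{proof}
Choose $\cN$ so that all $f\in\cN$ are uniformly bounded in $C^2$, have the same number of critical points, and satisfy $|\nabla f|\ge C^{-1}d(\cdot,\mathrm{Crit}f)$. Then regular level sets have uniformly bounded length. Indeed, the divergence theorem for $\nabla f/|\nabla f|$ bounds this length by $C\int|\nabla^2f|/|\nabla f|\le C$. Gradient lines have uniformly bounded length too, because this length is $\int df/|\nabla f|$, and $C|\nabla f|^2$ is at least the distance from $f$ to the set of critical values.

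Both $c$ and $X_tc$ are regular level curves. Apply~\eqref{swept} to a lift of $c$ traversed $n$ times, divide by $n$ and let $n\to\infty$. This gives the second estimate.

The critical level sets of $f_0$ cut $M$ into a bounded number of annuli, whose closures cover $M$. Any two points of one annulus are joined by a level arc followed by a gradient arc. By Lemma~\ref{l:ident}, the first estimate thus reduces to
\begin{equation}\label{goal}
\Big|\int_{X_t\gamma}\lambda\Big|\le C(1+V|t|)
\end{equation}
for a lift $\gamma$ of such an arc. For a level arc this is clear, as $|X_t\gamma|\le C$.

Let $\gamma$ be a gradient arc, parametrized by the value $s\in[s_0,s_1]$ of $f_0$, and put $\zeta=X_t\gamma$. Then $f_1(\zeta(s))=s$, and $[s_0,s_1]$ contains no critical value of $f_1$. So $\zeta$ projects into an annulus $A\subset M$ foliated by level circles $c_s$ of $f_1$, $s\in[s_0,s_1]$. Let $\zeta'(s)$ be the gradient arc of $f_1$ starting at $\zeta(s_0)$, with the same parametrization.

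Suppose that the circles $c_s$ are contractible. Then $A$ lies in an embedded disc, which lifts to a disc of area at most $|M|$ containing $\zeta$. Apply Lemma~\ref{l:index} with $\gamma'$ equal to $\zeta'$ followed by a level arc. Since $|\gamma|+|\gamma'|\le C$, we obtain~\eqref{goal}.

Suppose that the circles are not contractible. Then $\zeta$ lies in a strip which covers $A$ and is foliated by lines covering the $c_s$. Let $l_s$ be the segment of such a line from $\zeta'(s)$ to $\zeta(s)$. The distance between its ends is at most $|\zeta'|+|\gamma|+2V|t|$. On the other hand, $d(x,g^nx)\ge|n|/C$ for every $x$ and every nontrivial deck transformation $g$. Hence $l_s$ covers $c_s$ at most $C(1+V|t|)$ times. It follows that both the length of $l_{s_1}$ and the area of $\bigcup_sl_s$ are at most $C(1+V|t|)$. This union is a chain with boundary $\zeta-l_{s_1}-\zeta'$, and Stokes' theorem gives~\eqref{goal}.
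\end{proof}

\section{Rigid sets and closed fluid motions}\label{s:rigid}

In the space $\cY$ an approximate return of the vorticity can force an exact return of every particle. The reason is the following lemma, valid on any $M$.

\begin{lemma}\label{l:rigid}
There is a measurable set $A\subset M$ such that the only area-preserving homeomorphism $X$, with $X^{\pm1}$ H\"older continuous, which preserves $A$ up to a null set is the identity.
\end{lemma}

\begin{proof}
Let $\cK_n$ be the set of area-preserving homeomorphisms such that
$$
d(X^{\pm1}x,X^{\pm1}y)\le n\,d(x,y)^{1/n}\ \text{ for all }x,y\,,\qquad \max_xd(Xx,x)\ge 1/n\,.
$$
These sets are compact in the uniform topology, and their union contains all the maps in question except the identity. Measurable sets modulo null sets form a complete metric space with distance $|A\triangle A'|$. By compactness, the sets preserved by some element of $\cK_n$ form a closed subset of it. By Baire's theorem it suffices to show that this subset has empty interior.

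Fix $r$ with $nr^{1/n}+3r<1/n$. Any measurable set can be approximated by a finite union $A$ of disjoint closed geodesic discs of radii less than $r$. Adding tiny discs and adjusting the radii, we make $A$ $r$-dense and the areas of its discs distinct. If $X\in\cK_n$ preserves $A$ up to a null set, then it preserves the support of $1_A\mu$, which is $A$ itself. So it maps each disc to itself. Then $d(Xx,x)\le nr^{1/n}+3r<1/n$ for all $x$, a contradiction.
\end{proof}

We call a solution in $\cY$ a \emph{closed motion} if $X_T$ is the identity of $M$ for some $T\ne0$. Reversing time if necessary, we assume $T>0$.

\begin{lemma}\label{l:closed}
If $M$ has genus at least two, every closed motion satisfies
\begin{equation}\label{area}
T\cE(u_0)=-\int_M\omega_0\Lambda_T\,.
\end{equation}
In particular $\|u_0\|_2\le\|\lambda\|_\infty\|\omega_0\|_2$.
\end{lemma}

\begin{proof}
The lift of $X_T$ is a deck transformation which commutes with all the others, so it is the identity. Thus all trajectories are contractible loops. Consequently $\Lambda_T$ is the area which they enclose, and it is a function on $M$. Moreover $\int_0^T\langle h,u_s\rangle ds=0$ for harmonic $h$, since $h^\flat$ integrates to zero along each trajectory.

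Approximate $u_0$ by smooth fields $u_0^n$ as in Section~\ref{s:prel}. By~\eqref{flux}, the harmonic parts of $\beta_T^n$ tend to zero. Let $\gamma$ be the Euclidean segment between points $a',a$ of a fixed compact subset of $\widetilde M$. Extend it by two short segments to a path $\gamma_n'$ with the same endpoints as $X_T^n\gamma$. The loop $X^n_T\gamma-\gamma_n'$ lies in a convex neighborhood of $\gamma$ whose area tends to zero. By Lemma~\ref{l:index}, $\int_{X_T^n\gamma}\lambda\to\int_\gamma\lambda$. Then~\eqref{swept} shows that
$$P^n_T(a)-P^n_T(a')\to-\Lambda_T(a)+\Lambda_T(a')$$
uniformly in $a,a'$. Since vorticities have zero mean, \eqref{area} is the limit of~\eqref{action}. The last claim follows from $|\int\omega_0\Lambda_T|\le\|\lambda\|_\infty\int_0^T\|\omega_s\|_2\|u_s\|_2\,ds$.
\end{proof}

\begin{proposition}\label{p:closed}
If $M$ has constant curvature $\varkappa\le0$, every closed motion has zero vorticity.
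\end{proposition}

\begin{proof}
After rescaling the metric, either $\varkappa=0$ and $\widetilde M=\C$, or $\varkappa=-1$ and $\lambda=dx/y$. The lift of $X_T$ is a translation in the first case and the identity in the second. We regard tangent vectors as complex numbers.

For a nonzero tangent vector $n$ put $Q=(\nabla_nu)/n$. In the positive orthonormal frame whose first vector points along $n$, the matrix of $\nabla u$ has the form
$\big(\begin{smallmatrix}p&q'\\ q&-p\end{smallmatrix}\big)$. Here $Q=p+iq$ and $\omega=q-q'$, whence
\begin{equation}\label{pointwise}
\omega\im Q=|Q|^2+\det\nabla u\,.
\end{equation}
Integrating the identity $\diver\nabla_uu=\tr(\nabla u)^2+\varkappa|u|^2$, we also get
\begin{equation}\label{bochner}
\int_M\det\nabla u=\tfrac12\varkappa\,\cE(u)\,,
\end{equation}
first for smooth divergence-free fields and then, by density in $H^1$, for $u\in\cY$.

Since $X_t$ need not be differentiable, we use finite differences. Let $F$ be a relatively compact fundamental domain, $e\in\{1,i\}$ and $r>0$. For $(a,t)\in F\times[0,T]$ put
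$$\xi=X_t(a+re)-X_t(a)\,,\qquad n=\xi/|\xi|\,,$$
and let $Q_r(a,t)$ be the value of $Q$ for the field $u_t$ and the vector $n$ at the point $X_ta$. The loop $t\mapsto\xi$ has index zero around the origin. Indeed, the index of $t\mapsto X_tb-X_ta$ is the same for all pairs $a\neq b$, and it vanishes when $\im b$ is large enough. Hence
\begin{equation}\label{zero}
\int_0^T\im(\dot\xi/\xi)\,dt=0\,.
\end{equation}

Let $Du$ be the derivative of $u$ in the coordinate $z$. By Morrey's inequality,
$$
\frac{|u(z+\xi)-u(z)-Du(z)\xi|}{|\xi|}\le C\Big(|\xi|^{-2}\int_{B(z,|\xi|)}|Du-Du(z)|^3\Big)^{1/3}.
$$
The supremum of the right-hand side over $|\xi|\le\tau$ tends to zero almost everywhere as $\tau\to0$. By the maximal theorem it is dominated by a function which is bounded in $L^4_{loc}$, uniformly in time. Since $\xi\to0$ uniformly as $r\to0$, and $X_t$ preserves area, we conclude that
\begin{equation}\label{quot}
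\dot\xi/\xi=\big(Du_t(X_ta)\,n\big)/n+o(1)\qquad\text{in }L^2(F\times[0,T])\,.
\end{equation}

If $\varkappa=-1$, then $(\nabla_nu)/n=(Du\,n)/n+iu/y$, and $\im(iu/y)=\lambda(u)$. So \eqref{zero} and \eqref{quot} give $\int_0^T\im Q_r\,dt=\Lambda_T+o(1)$ in $L^2(F)$. Multiply by $\omega_0$ and integrate over $F$. Using \eqref{transport}, \eqref{area}, \eqref{pointwise} and \eqref{bochner}, we get
$$
\|Q_r\|_2^2-\tfrac12T\cE(u_0)=-T\cE(u_0)+o(1)\,.
$$
This is possible only if $u_0=0$.

If $\varkappa=0$, the same computation gives $\|Q_r\|_2\to0$. By~\eqref{quot}, $\dot\xi/\xi\to0$ in $L^2$, and so $n=e\exp(i\int_0^t\im(\dot\xi/\xi))$ tends to $e$ in $L^2$. Since $|Du\,e|\le|Q_r|+|Du|\,|n-e|$, it follows that $Du\,e=0$ almost everywhere. As this holds for $e=1$ and $e=i$, the vorticity vanishes.
\end{proof}

\section{Non-recurrence theorems for the 2D Euler equation}\label{s:main}

We can now prove the results announced in the Introduction. We start with spheres and flat tori.

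\begin{theorem}\label{thm:low}
Let $M$ be a sphere with any Riemannian metric, or a flat torus. For each $\bar u\in\SVect^\infty$ and $\e>0$ there is $u_*\in\SVect^\infty$, with $\|\rot u_*-\rot\bar u\|_1<\e$, such that the open unit ball $\cU\subset\cY$ centered at $u_*$ is wandering. Moreover, there are $c,C>0$ such that every classical solution starting in $\cU$ satisfies
$$\|\nabla\omega_t\|_1\ge c|t|-C\qquad\text{for all }t\in\R\,.$$
\end{theorem}

\begin{proof}
Take $u_*$ from Proposition~\ref{p:vortex} with $\Gamma<\e/4$. If $u_0$ and $u_t$ both belong to $\cU$, then \eqref{growth} applies to $w=\rot u_*$. This bounds $|t|$ by a constant independent of $u_0$. For the second claim apply~\eqref{growth} to smooth functions converging to $\omega_t$ in $C^1$.
\end{proof}

Harmonic fields are the steady potential flows on $M$. In higher genus, wandering sets accumulate at them.

\begin{theorem}\label{thm:high}
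Let $M$ have genus at least two and any Riemannian metric, and let $h\neq0$ be a harmonic field. Then there is $v\in\SVect^\infty$ such that, for all small $\e>0$, the field $h+\e v$ has a wandering neighborhood in $\SVect^k$.
\end{theorem}

\begin{proof}
Rescaling time, assume $\|h\|_2=1$. The form $i_h\mu$ is harmonic and nonzero, so it has nonzero integral over some simple closed curve $c_*$. Choose a Morse function $f_*$ with zero mean which has $c_*$ as a component of a regular level set. Let $\cN$ be an open neighborhood as in Proposition~\ref{p:morse}, so small that each $f\in\cN$ has a regular level circle homologous to $c_*$. Put $v=Kf_*$ and
$$
\cU=\{u\in\SVect^k:\ \|\Pi u-h\|_2<\e,\ \ \e^{-1}\rot u\in\cN\}\,.
$$
This is an open neighborhood of $h+\e v$. For $u_0\in\cU$ we have $\cE(u_0)=1+O(\e)$ and $V\le C$. Here and below the constants do not depend on $\e$.

Let $h_1$ be the harmonic field such that $\int h_1^\flat\wedge\beta=\int_{c_*}\beta$ for all closed forms $\beta$. Taking $\beta=i_h\mu$, we see that $\langle h_1,h\rangle\neq0$. Hence $h=\tau h_1+h_2$ with $h_2\perp h_1$ and $\|h_2\|_2<1$.

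Suppose that $u_0,u_t\in\cU$. By~\eqref{transport}, Proposition~\ref{p:morse} applies to $f_0=\omega_0/\e$ and $f_1=\omega_t/\e$. Together with~\eqref{flux} it gives
$$
\Big|\int_0^t\langle h_1,u_s\rangle\,ds\Big|=\Big|\int_{c_*}\beta_t\Big|\le C\,,\qquad \Big|\int\omega_0P_t\Big|\le C\e(1+|t|)\,.
$$
Insert $\Pi u_0=\tau h_1+h_2+O(\e)$ in~\eqref{action}. We obtain
$$
(1-C\e)|t|\le C+(\|h_2\|_2+C\e)|t|\,.
$$
For small $\e$ this bounds $|t|$ by a constant independent of $u_0$.
\end{proof}

In the Yudovich space wandering is the typical behavior.

\begin{theorem}\label{thm:dense}
Let $M$ be a flat torus or a surface of constant negative curvature. Then the fields having a neighborhood $\cU$ with
\begin{equation}\label{never}
\cS_t(\cU)\cap\cU=\emptyset\qquad\text{for all }t\ne0
\end{equation}
form an open and dense subset of $\cY$. For an arbitrary metric on a surface of genus at least two, they are dense in the nonempty open cone
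$\{u\in\cY:\|\lambda\|_\infty\|\rot u\|_2<\|u\|_2\}$.
\end{theorem}

\begin{proof}
Openness is clear. Let $\cO$ denote $\cY$ in the first case and the cone in the second; the cone contains all nonzero harmonic fields. By Proposition~\ref{p:closed} and Lemma~\ref{l:closed}, no closed motion with nonzero vorticity starts in $\cO$. Given $u\in\cO$, a small $\delta>0$ and the set $A$ of Lemma~\ref{l:rigid}, put
$$
g=2\delta\Big\lfloor\frac{\rot u}{2\delta}\Big\rfloor+\delta\,1_A\,,\qquad u_*=\Pi u+Kg\,.
$$
Then $\|u_*-u\|_\cY\le C\delta$, and $\rot u_*$ differs from $g$ by a constant. Let $\cU$ be the set of fields in $\cO$ whose vorticity is at $L^\infty$-distance less than $\delta/2$ from $\rot u_*$.

Suppose that $u_0,u_t\in\cU$ for some $t\neq0$. By~\eqref{transport}, $\|g\circ X_t-g\|_\infty<\delta$. Since $g$ takes values in $\delta\Z$, we get $g\circ X_t=g$ almost everywhere. But $A$ is the set where $g/\delta$ is odd, so $X_t$ preserves $A$ and is the identity. Thus the motion is closed, and $\omega_0=0$. Then $\|\rot u_*\|_\infty<\delta/2$, so $g$ is constant and $A$ has zero or full measure. This contradicts Lemma~\ref{l:rigid}.
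\end{proof}

The absence of returns at small times in~\eqref{never} is possible only because these vorticities are discontinuous. No such effect is present in Theorems~\ref{thm:low} and~\ref{thm:high}, whose wandering sets are neighborhoods of smooth fields. The three theorems together give the following.

\begin{theorem}\label{thm:main}
Let $M$ be a closed oriented Riemannian surface which is not a non-flat torus. Then the Euler flow has a wandering open set in $\cY$, and in $\SVect^k$ for $k=\infty$ and for every non-integer $k>3$.
\end{theorem}

\begin{proof}
For spheres and flat tori take the ball of Theorem~\ref{thm:low} and its intersection with $\SVect^k$. In higher genus use Theorem~\ref{thm:high} for $\SVect^k$ and Theorem~\ref{thm:dense} for $\cY$.
\end{proof}

\begin{corollary}
On these surfaces there is a nonempty open set $\cU\subset\SVect^\infty$ such that:
\begin{enumerate}
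\item every invariant Borel probability measure of the Euler flow vanishes on $\cU$, so none has full support;
\item the Euler flow is not topologically mixing on any invariant set which meets $\cU$, in particular on the intersection of the coadjoint orbit and the energy level of any point of $\cU$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\cU$ wandering. For large $T$ the sets $\cS_{nT}(\cU)$, $n\in\Z$, are disjoint and have equal measure. This gives the first claim, and the second follows from the definition of mixing.
\end{proof}

\begin{remark}\label{rem:last}
Two cases are left open.
\begin{itemize}
\item On a non-flat torus neither of our mechanisms applies. The harmonic part of the velocity is not conserved, and the area form has no bounded primitive on the universal cover.
\item For a circle-invariant solution on the product $M\times S^1$, the horizontal velocity solves~\eqref{euler} on $M$. So Theorem~\ref{thm:main} gives wandering sets among such three-dimensional flows. It does not give a set which is open among all smooth fields on a closed $3$-manifold, the setting of~\cite{KKP}: our estimates use the conservation of $\|\omega\|_\infty$, which is lost through vortex stretching.
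\end{itemize}
\end{remark}

\end{document}
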